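# HARNACK AND GAUSSIAN ESTIMATES FOR INHOMOGENEOUS RANDOM WALKS ON GROUPS

Claude

*Autonomous unpublished manuscript*

We prove the parabolic Harnack inequality and two-sided Gaussian bounds for centered random walks on groups of polynomial growth whose step law depends arbitrarily on the position. We also determine all groups and all uniformly elliptic families of step laws for which these estimates hold in every environment.

**1. Introduction.** Let $G$ be an infinite group generated by a finite set $\Gamma=\Gamma^{-1}$ containing the identity $e$. Let $d$ be the word distance and $B_r(x)=\{y: d(x,y)\le r\}$. Fix $\alpha>0$, and let $\mathcal P_\alpha$ be the set of probability measures on $\Gamma$ giving mass at least $\alpha$ to every point. An *environment* is an arbitrary map $\pi:G\to\mathcal P_\alpha$. It defines a Markov chain by

$$\mathbf P[S_{n+1}=xs\mid S_n=x]=\pi(x,s),\qquad x\in G,\ s\in\Gamma .$$

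In general this chain is neither reversible nor invariant under any translation. We write $p_n(x,y)=\mathbf P_x[S_n=y]$ and $Lf(x)=\sum_s\pi(x,s)(f(xs)-f(x))$. The adjoint equation is

$$\sum_{s\in\Gamma}M(ys^{-1})\,\pi(ys^{-1},s)=M(y),\qquad y\in G.\tag{1.1}$$

For a positive function $M$ we put $V(x,r)=\sum_{y\in B_r(x)}M(y)$.

Suppose that $G$ has polynomial growth. By Gromov's theorem [10] it has a nilpotent subgroup $N$ of finite index, and by [2] the cardinality $|B_r|$ of a ball is comparable to a power of $r$. Fix coset representatives $t$, including $e$, and write $x=\nu(x)t$ with $\nu(x)\in N$. Let $\phi:N\to\mathbf R^k$ be a homomorphism whose components form a basis of $\mathrm{Hom}(N,\mathbf R)$. We call the walk *centered* if there is $\Phi:G\to\mathbf R^k$ such that

$$L\Phi=0\quad\text{and}\quad \chi=\Phi-\phi\circ\nu\ \text{ is bounded.}\tag{1.2}$$

This does not depend on the choices made, because passing from a nilpotent group to a subgroup of finite index does not change $\mathrm{Hom}(\cdot,\mathbf R)$.

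THEOREM 1. *Let $G$ have polynomial growth and let the walk be centered. Then* (1.1) *has a positive solution $M$, which is unique up to a constant factor. For $n\ge1$ and $d(x,y)\le n$,*

$$\frac{M(y)}{C\,V(x,\sqrt n)}\exp\Big(-\frac{C\,d(x,y)^2}{n}\Big)\le p_n(x,y)\le\frac{C\,M(y)}{V(x,\sqrt n)}\exp\Big(-\frac{d(x,y)^2}{Cn}\Big).\tag{1.3}$$

*The constant $C$ depends only on $G$, $\Gamma$, $\alpha$ and a bound for $\chi$.*

The main step is a parabolic Harnack principle, Theorem 3 below. The next result shows that superpolynomial growth and drift are the only obstructions to either estimate.

THEOREM 2. *Let $G$ be any infinite finitely generated group and let $\mathcal K\subset\mathcal P_\alpha$ be nonempty. The following are equivalent.*

(a) *For every environment $\pi:G\to\mathcal K$, the Harnack principle* (2.4) *holds with some constant.*

(b) *For every environment $\pi:G\to\mathcal K$, the estimate* (1.3) *holds with some positive function $M$ and some constant.*

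(c) *$G$ has polynomial growth, and there is $\Phi:G\to\mathbf R^k$ such that*

$$\Phi(hx)=\phi(h)+\Phi(x),\qquad \sum_s\mu(s)\Phi(xs)=\Phi(x),\qquad h\in N,\ x\in G,\ \mu\in\mathcal K .$$

*When these hold, the constants in* (a) *and* (b) *can be chosen independently of $\pi$.*

We add some remarks on the hypotheses and on earlier work.

(i) If $G$ is nilpotent, every environment with $\pi(x,s)=\pi(x,s^{-1})$ is centered: take $N=G$ and $\Phi=\phi$. For virtually nilpotent groups symmetry is not enough. On the infinite dihedral group, with $\Gamma=\{e,s,t\}$ and $s^2=t^2=e$, all measures are symmetric. Yet (c) holds only if $\mu(s)/\mu(t)$ is the same for all $\mu\in\mathcal K$.

(ii) On groups of polynomial growth, Gaussian estimates are due to Hebisch and Saloff-Coste [13] for a constant symmetric step law, and to Alexopoulos [1] for a constant centered one. Delmotte's theorem [6] covers reversible chains with bounded elliptic conductances. For arbitrary environments with symmetric increments, the known results concern $\mathbf Z^d$. The Harnack principle there is due to Lawler [20] and Kuo and Trudinger [19], and the Gaussian estimates to Mustapha [22]. To our knowledge neither was known for any group that is not virtually abelian, not even for the discrete Heisenberg group.

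(iii) The normalization of $p_n$ by a global adjoint solution, and the doubling property of that solution, are taken from [22]. They go back to Bauman [3] and Escauriaza [7] for differential operators. The passage from the Harnack principle to (1.3) in [22] uses boundary Harnack estimates in Euclidean balls. We avoid these by working on the whole group.

(iv) On $\mathbf Z^d$ the Harnack principle rests on the Aleksandrov–Bakelman–Pucci inequality, as in the theory of Krylov and Safonov [18]. The convexity argument behind that inequality is not available on nilpotent groups. For differential operators on the Heisenberg group, Gutiérrez and Tournier [11] proved a Harnack inequality for ellipticity ratios close to one. For kinetic equations the same obstacle was recently removed by Hao and Zhang [12], and in the exposition [21] of a proof found by the AI system Astra. Those proofs bound an entropy along a Gaussian smoothing that has exact commutation relations with the equation.

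(v) Our substitute for that inequality, (2.3) below, is also an entropy bound. As in [12, 21], the point is that bounded coefficients have square-summable oscillation across scales. The mechanism is different. We average the coefficients in time along each trajectory and freeze them shortly before the terminal time, a device used for densities in [5, 9]. We then pay for the errors at all scales with the Jensen gaps of a logarithm. No commutation relation is needed.

Section 2 states the probabilistic estimates and the Harnack principle, and gives an application to finite groups. Section 3 constructs $M$ and proves that it is doubling. Theorems 1 and 2 are deduced in Section 4. The results stated in Section 2 are proved in Section 5, which does not use Sections 3 and 4.

**2. Potential theory.** Time intervals are intervals of integers. A function $u$, defined on $A\Gamma\times[m,m']$, is *caloric* in $A\times[m,m']$ if

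$$u(x,n+1)=\sum_s\pi(x,s)\,u(xs,n),\qquad x\in A,\ m\le n<m'.$$

Then $u(S_j,n-j)$ is a martingale until it leaves the cylinder. If $u\ge0$ and $A$ contains a path of length at most $j$ from $x$ to $y$, then $u(x,n+j)\ge\alpha^ju(y,n)$. We refer to this fact as *ellipticity*.

Unless stated otherwise, the hypotheses of Theorem 1 are in force, and $c,C$ are positive constants with the dependence indicated there.

PROPOSITION 1. *For $n\ge1$ and $r>0$,*

$$\mathbf P_x\Big[\max_{j\le n}d(x,S_j)\ge r\Big]\le Ce^{-cr^2/n}.\tag{2.1}$$

*For each $\eta\in(0,1)$ there is $c_\eta>0$ such that*

$$\mathbf P_x[S_n\in B_{\eta\sqrt n}(y)]\ge c_\eta\quad\text{if } d(x,y)\le\min(n,\sqrt n/\eta).\tag{2.2}$$

*For each $\varepsilon>0$ there is $\delta>0$ such that, for all integers $r\ge1$ and all $E\subset G\times\mathbf Z$,*

$$|E|\le\delta r^2|B_r|\quad\Longrightarrow\quad\sum_{0\le n<r^2}\mathbf P_x[(S_n,n)\in E]\le\varepsilon r^2.\tag{2.3}$$

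THEOREM 3 (Parabolic Harnack principle). *Let $r\ge2$ be an integer, and let $u\ge0$ be caloric in $B_{2r}(x)\times[0,4r^2]$. Then*

$$\max_{B_r(x)\times[r^2,2r^2]}u\le C\min_{B_r(x)\times[3r^2,4r^2]}u.\tag{2.4}$$

For symmetric increments on nilpotent groups the constant is uniform in the group, and the group may be finite.

COROLLARY 1. *Let $G$ be a nontrivial nilpotent group of step at most $\sigma$, finite or infinite, and suppose that $\pi(x,s)=\pi(x,s^{-1})$. Then* (2.4) *holds with $C=C(\sigma,\alpha)$. If $G$ is finite, with diameter $R\ge2$ and stationary law $M$, then*

$$C^{-1}M(y)\le p_n(x,y)\le CM(y),\qquad n\ge3R^2,$$

*and the total variation mixing time lies between $R^2/C$ and $CR^2$.*

PROOF. Consider the free nilpotent group of step $\sigma$ on letters $x_s$, $s\in\Gamma\setminus\{e\}$, mapped onto $G$ by $x_s\mapsto s$. There are at most $1/\alpha$ letters. Lift the walk by giving each of $x_s^{\pm1}$ the probability $\pi(x,s)/2$. The lifted walk is centered, balls map onto balls, and caloric functions lift to caloric functions. So (2.1) and (2.4) descend to $G$.

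If $G$ is finite, (2.4) gives $p_{2R^2}(z,y)\le Cp_{3R^2}(x,y)$ for all $x,y,z$. Averaging over $z$, or over $x$, with respect to $M$ gives the two bounds, and they persist at later times. Doeblin's argument then bounds the mixing time from above. For the lower bound, apply (2.1) to two starting points at distance $R$. □

**3. The global adjoint solution.**

PROPOSITION 2. *Equation* (1.1) *has a positive solution. Every positive solution satisfies $M(ys)\ge\alpha M(y)$ for $s\in\Gamma$, and*

$$V(x,2r)\le CV(x,r),\qquad r\ge1.\tag{3.1}$$

PROOF. The first inequality is read off from (1.1). Let $G_l$ be the Green function of the walk killed outside $B_l(e)$, and choose $z_l$ with $d(e,z_l)=l$. The function $G_l(z_l,\cdot)/G_l(z_l,e)$ solves (1.1) in $B_{l-1}(e)$. By the first inequality these functions are locally bounded above and below, uniformly in $l$. A subsequence converges to a positive solution.

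Iterating (1.1) gives $\sum_zM(z)p_n(z,y)=M(y)$. With $n=\lceil2r^2\rceil$, (2.2) yields

$$V(x,r)\ge\sum_{z\in B_{2r}(x)}M(z)\,\mathbf P_z[S_n\in B_r(x)]\ge cV(x,2r).\qquad\square$$

In particular,

$$V(y,r)\le C\big(1+d(x,y)/r\big)^CV(x,r),\qquad r\ge1.\tag{3.2}$$

**4. The Gaussian estimates.** Fix any positive solution $M$ of (1.1). For fixed $y$, the normalized kernel $p_n(x,y)/M(y)$ is caloric in $(x,n)$, and its sum in $x$ against $M$ equals $1$.

4.1. *The upper estimate.* Let $n\ge4$ and $r=\lfloor\sqrt n\rfloor$. By (2.4), $p_n(x,y)\le Cp_{3r^2}(z,y)$ for $z\in B_r(x)$. Summing against $M(z)$ gives

$$p_n(x,y)\le CM(y)/V(x,\sqrt n).\tag{4.1}$$

For $n\le3$ this follows from $M(x)p_n(x,y)\le M(y)$. So the upper estimate holds when $D=d(x,y)\le32\sqrt n$.

Let $D>32\sqrt n$, and put $r=\lfloor D/8\rfloor$, so that $r\ge\max(2,\sqrt n)$. Let $\tau$ be the first time at which $d(x,S_\tau)\ge D/2$, and put $z=S_\tau$. Then $y\notin B_{2r}(z)$. Hence $p_j(\cdot,y)$, extended by zero for $j<0$, is caloric in $B_{2r}(z)\times\mathbf Z$. By (2.4), (4.1) and (3.1),

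$$p_j(z,y)\le Cp_{2r^2}(z,y)\le\frac{CM(y)}{V(z,r)}\le\frac{CM(y)}{V(x,\sqrt n)},\qquad0\le j\le n.$$

The strong Markov property bounds $p_n(x,y)$ by $\mathbf P_x[\tau\le n]$ times the last quantity. Now apply (2.1).

4.2. *The lower estimate and uniqueness.* Let $m=\lfloor n/2\rfloor\ge1$. If $u\ge0$ is caloric in $G\times[0,\infty)$ and $D=d(x,z)\le n/2$, then

$$u(z,m)\le\exp\big(C(1+D^2/n)\big)\,u(x,n).\tag{4.2}$$

To see this, put $r=\lfloor\frac16\min(\sqrt n,n/D)\rfloor$. If $r<2$, then $n\le144(1+D^2/n)$, and ellipticity suffices. Otherwise, split $[m,n]$ into $p$ intervals with lengths in $[2r^2,3r^2]$. Then $pr\ge D$ and $p\le C(1+D^2/n)$. Apply (2.4) $p$ times along a geodesic.

By the upper estimate, (3.1) and (3.2), there is a constant $A$ such that

$$\sum_{d(z,y)>A\sqrt m}M(z)\,p_m(z,y)\le M(y)/2.$$

So some $z\in B_{A\sqrt m}(y)$ satisfies $p_m(z,y)\ge cM(y)/V(y,\sqrt n)$. If $d(x,z)\le n/2$, then (4.2) gives

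$$p_n(x,y)\ge\frac{M(y)}{V(y,\sqrt n)}\exp\big(-C(1+d(x,y)^2/n)\big).$$

If $d(x,z)>n/2$, or if $n=1$, then $n\le C(1+d(x,y)^2/n)$, and the same bound follows from $p_n(x,y)\ge\alpha^n$. By (3.2) we obtain (1.3).

For large $n$, (1.3) shows that $M(y)/M(e)$ is comparable to $p_n(e,y)/p_n(e,e)$, with constants independent of $y$ and $M$. Hence the ratio of any two positive solutions is bounded away from zero. Given two solutions $M,M'$, let $\lambda=\inf M'/M$. The nonnegative solution $M'-\lambda M$ cannot be positive, so it vanishes identically. This proves Theorem 1.

4.3. *Proof of Theorem 2.* Under (c), all environments are centered with the same $\chi$, which takes finitely many values. So Theorems 1 and 3 give (a) and (b), with uniform constants.

Conversely, we first show that either (a) or (b) implies, for each environment,

$$\mathbf P_z[S_{48r^2}\in B_{2r}(x)]\ge c,\qquad z\in B_{4r}(x),\ r=2,3,\dots\tag{4.3}$$

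Under (b), sum the lower bound for $p_{r^2}(x,\cdot)$ over $B_{2r}(x)$. This gives $V(x,2r)\le CV(x,r)$. Summing the lower bound for $p_{48r^2}(z,\cdot)$ over $B_{2r}(x)$ then gives (4.3).

Under (a), we use the extension argument of [22, Lemma 1]. Put $u(z,n)=\mathbf P_z[S_n\in B_{2r}(x)]$ for $n\ge0$, and $u=1$ for $n<0$. This function is caloric in $B_{2r}(x)\times\mathbf Z$ and in $G\times[0,\infty)$. Eight applications of (2.4) give $u(x,16r^2)\ge c$. One more, with radius $4r$, gives (4.3).

Fix $\mu_0\in\mathcal K$. For the constant environment $\mu_0$ the counting measure is invariant, so (4.3) gives $|B_{4r}|\le C|B_{2r}|$. Thus $G$ has polynomial growth.

Call $\pi$ periodic if $\pi(hx)=\pi(x)$ for $h\in N$. Such a walk projects to an irreducible chain on the finite set $N\backslash G$, with a positive stationary law $m_\pi$. Let $\Psi$ satisfy $\Psi(hx)=\phi(h)+\Psi(x)$. Then $\Psi$ is Lipschitz, and $L_\pi\Psi$ is a function on $N\backslash G$. By the ergodic theorem and the law of large numbers for martingales, $\Psi(S_n)/n\to m_\pi(L_\pi\Psi)$ almost surely. So (4.3) forces

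$$m_\pi(L_\pi\Psi)=0.$$

For $\pi\equiv\mu_0$ and $\Psi=\phi\circ\nu$, this allows us to solve the Poisson equation on $N\backslash G$. We obtain $\Phi$ with $\Phi(hx)=\phi(h)+\Phi(x)$ and $L_{\mu_0}\Phi=0$. Given $\mu\in\mathcal K$ and $x\in G$, let $\pi$ equal $\mu$ on $Nx$ and $\mu_0$ elsewhere. Then

$$0=m_\pi(L_\pi\Phi)=m_\pi(Nx)\,L_\mu\Phi(x).$$

This proves (c). □

**5. Proofs of the results of Section 2.**

5.1. *Elliptic walks on a free nilpotent Lie group.* Let $\mathbb G$ be the free nilpotent Lie group of step $\sigma$ generated by left invariant fields $X_1,\dots,X_k$ (see [8]). Let $\delta_r$ be its dilations, $Q$ its homogeneous dimension and $|x|$ the Carnot–Carathéodory norm. For a word $I$, we write $X^I$ for the corresponding product of the $X_i$. The first-layer component $\bar x\in\mathbf R^k$ of $\log x$ is a homomorphism. For $v\in\mathbf R^k$ we write $\exp v=\exp\sum v_iX_i$.

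An *elliptic walk* is an adapted process $(Y_n,\mathcal F_n)$ in $\mathbb G$ whose increments $\xi_n=Y_{n-1}^{-1}Y_n$ satisfy, for some $\beta\ge1$,

$$|\xi_{n+1}|\le\beta,\qquad\mathbf E[\bar\xi_{n+1}\mid\mathcal F_n]=0,\qquad\mathbf E[\bar\xi_{n+1}\bar\xi_{n+1}^{\,T}\mid\mathcal F_n]\ge\beta^{-1}I.$$

No Markov property is assumed. In Sections 5.1–5.3, constants depend only on $k,\sigma,\beta$. The estimates remain valid conditionally on the past at a stopping time.

Taylor's formula along $t\mapsto x\exp(t\log\xi)$ gives, for $|\xi|\le\beta$,

$$f(x\xi)=f(x)+\sum_i\bar\xi_iX_if(x)+\sum_{i,i'}\gamma_{ii'}(\xi)X_iX_{i'}f(x)+O\Big(\max_{3\le|I|\le3\sigma}\sup_{|y|\le C}|X^If(xy)|\Big).\tag{5.1}$$

The symmetric part of $\gamma(\xi)$ is $\frac12\bar\xi\bar\xi^{\,T}$, and its antisymmetric part records the second layer of $\log\xi$. The matrices $a_n=\mathbf E[\gamma(\xi_{n+1})\mid\mathcal F_n]$ therefore lie in a compact convex set

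$$\mathcal A=\{a:\ |a|\le C,\ a+a^T\ge\beta^{-1}I\}.$$

LEMMA 1. *An elliptic walk with $Y_0=e$ satisfies*

$$\mathbf P\Big[\max_{j\le n}|Y_j|\ge r\Big]\le Ce^{-cr^2/n}.\tag{5.2}$$

*For each $\eta\in(0,1)$ there are $c_\eta>0$ and $n_\eta$ such that*

$$\mathbf P\big[|y^{-1}Y_n|\le\eta\sqrt n\big]\ge c_\eta,\qquad n\ge n_\eta,\ |y|\le\sqrt n/\eta.\tag{5.3}$$

PROOF. Let $\tau$ be the exit time from the ball of radius $R\ge\beta$. Take a smooth $f$ with $0\le f\le1$, $f(e)=0$ and $f=1$ outside the unit ball. Applying (5.1) to $f\circ\delta_{1/R}$ gives $\mathbf P[\tau\le n]\le Cn/R^2$. Hence $\mathbf Ee^{-\tau/R^2}\le\theta$ for a constant $\theta<1$.

Reaching distance $r$ requires at least $\lfloor r/2R\rfloor$ successive exits from such balls. So the probability in (5.2) is at most $e^{n/R^2}\theta^{r/2R-1}$. We may assume $r\le\beta n$. Taking $R=Kn/r$ with $K$ large proves (5.2).

For (5.3), put $R=\sqrt n$. We first show the following. Given $\eta'>0$, for every sufficiently small $\epsilon>0$, for $m=\lceil\epsilon n\rceil$ and for $n$ large,

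$$\mathbf P\big[|\exp(-Rv)Y_m|\le\eta'R\big]\ge c(\epsilon),\qquad|v|\le1.\tag{5.4}$$

Let $\mathrm{Cov}_i$ be the conditional covariance of $\bar\xi_{i+1}$, and put

$$\Xi=\prod_{i<m}\Big(1+\frac Rm\,\bar\xi_{i+1}\cdot\mathrm{Cov}_i^{-1}v\Big).$$

For large $n$ this is a probability density, and $\mathbf E\Xi^2\le e^{C/\epsilon}$. Under $\tilde{\mathbf P}=\Xi\,\mathbf P$, the conditional mean of each $\bar\xi_{i+1}$ is $Rv/m$.

Let $0\le f_0\le1$ be smooth, supported in $\{|x|\le\eta'\}$, with $f_0(e)=1$. The function $f(x,t)=f_0(\exp(-v)\,x\exp((1-t)v))$ solves $\partial_tf+\sum v_iX_if=0$. So the first order terms cancel when we apply (5.1) to $f(\delta_{1/R}Y_i,i/m)$. Summing over $i$ gives

$$\tilde{\mathbf E}f(\delta_{1/R}Y_m,1)\ge1-C(\eta')\,(m/R^2+1/R+1/m)\ge\tfrac12.$$

The Cauchy–Schwarz inequality now gives (5.4).

By (5.2), there is $A=A(\eta)$ such that at any given time before $n$ the walk is within $AR$ of $y$ with probability at least $\frac12$. The elements $\exp v$ generate $\mathbb G$. By compactness, there is $p$ such that every point of norm at most $A$ is within $\eta/2$ of a product of $p$ elements $\exp v$ with $|v|\le1$. Choose $\eta'$ so that inserting an error of norm at most $\eta'$ after each factor moves such a product by at most $\eta/2$. Take $\epsilon<1/2p$, and apply (5.4) $p$ times, starting at time $n-pm$. □

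For $a\in\mathcal A$, the operator $L_a=\sum a_{ii'}X_iX_{i'}$ is a sum of squares of a basis of the first layer, plus a drift in the second layer. Its diffusion semigroup has the form

$$P^a_tf(x)=\int f(x\,\delta_{\sqrt t}\,y)\,q^a(y)\,dy .$$

We use the following standard fact:

(H) *The probability densities $q^a$, $a\in\mathcal A$, form a bounded subset of the Schwartz space, and $a\mapsto q^a$ is Lipschitz in each Schwartz seminorm.*

For symmetric $a$, see [4]. In general, Hörmander's theorem [14] bounds each derivative of a solution of $\partial_tq=L_a^*q$ at a point by its $L^1$ norm in a neighborhood. The constants in the subelliptic estimates [17] depend only on bounds for the coefficients and for the spanning brackets, so they are uniform on $\mathcal A$. The coordinates of the diffusion are iterated stochastic integrals, whose moments are uniformly bounded. Left invariance then gives the Schwartz bounds.

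The Lipschitz property follows from

$$P_1^a-P_1^{a'}=\int_0^1P^a_tL_{a-a'}P^{a'}_{1-t}\,dt.$$

In the integrand, put the derivatives on the kernel whose time is at least $\frac12$. The other kernel is a probability measure with bounded moments.

5.2. *A logarithmic potential.* Let $w(y)=c(1+|y|)^{-Q-4}$ be a probability density on $\mathbb G$. For $j\ge0$ put

$$w_j(y)=2^{-jQ}w(\delta_{2^{-j}}y),\qquad A_jf(x)=\int f(xy)\,w_j(y)\,dy .$$

The operators $A_j$ are symmetric and preserve integrals. Also $w_{j+1}$ is comparable to $w_j$, and $w_j*w_j\le Cw_j$. Call $g\ge0$ *slow at scale $j$* if

$$g(xy)\le(1+2^{-j}|y|)^{Q+4}g(x),\qquad x,y\in\mathbb G.$$

By the triangle inequality, $A_jf$ is slow at scale $j$ for every $f\ge0$. For a Schwartz function $\zeta$ put

$$\|\zeta\|=\sup\frac{|\zeta|+\sum_i|X_i\zeta|}{w},\qquad\langle\zeta,f\rangle_j(x)=\int\zeta(y)\,f(x\,\delta_{2^j}y)\,dy .$$

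LEMMA 2. *Let $f\ge1$ be bounded, with $f-1$ integrable. There are bounded functions $H_j$ and $g_j\ge0$ such that $H_0=\log A_0f$, $H_{j+1}=H_j+g_j$, $g_j$ is slow at scale $j$, and*

$$|\langle\zeta,H_j\rangle_j|\le C\|\zeta\|\sqrt{g_j}\qquad\text{if }\textstyle\int\zeta=0,\tag{5.5}$$

$$\langle\zeta,H_j\rangle_j\le C\|\zeta\|+C2^{-jQ}\|f-1\|_1\qquad\text{if $\zeta$ is a probability density.}\tag{5.6}$$

*The constant $C$ does not depend on $f$ or $j$.*

PROOF. Put $u_0=A_0f$, $u_{j+1}=A_{j+1}u_j$ and $F_j=\log u_j$. The function $u_j$ is slow at scale $j$, which gives $u_{j+1}\ge cu_j$. The bound $w_j*w_j\le Cw_j$ gives $u_{j+1}\le Cu_j$. Hence $s=F_j(xy)-F_{j+1}(x)$ satisfies

$$|s|\le C+C\log(1+2^{-j}|y|).$$

Since $\int e^sw_{j+1}(y)\,dy=1$, the Jensen gap $\Delta_j=F_{j+1}-A_{j+1}F_j$ satisfies

$$\Delta_j(x)=\int(e^s-1-s)\,w_{j+1}(y)\,dy\in[0,C].$$

We have $s^2\le C(1+|s|)(e^s-1-s)$, and $(1+|y|)^2\log(2+|y|)\,w(y)$ is integrable. So the Cauchy–Schwarz inequality gives

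$$\int(1+2^{-j}|y|)\,|F_j(xy)-F_{j+1}(x)|\,w_j(y)\,dy\le C\sqrt{\Delta_j(x)}.\tag{5.7}$$

Define

$$g_j=\sum_{i\le j}2^{i-j-1}A_j\Delta_i,\qquad H_j=F_0+\sum_{l<j}g_l .$$

Then $g_j\le C$, and $g_j$ is slow at scale $j$. From $F_i-F_{i+1}=(I-A_{i+1})F_i-\Delta_i$ we obtain

$$H_j-F_j=\sum_{i<j}\Big[(I-A_{i+1})F_i+\sum_{l=i}^{j-1}2^{i-l-1}(A_l-I)\Delta_i-2^{i-j}\Delta_i\Big].\tag{5.8}$$

Fix $x$ and $j$, and assume $\|\zeta\|\le1$. Put $\tilde\zeta(z)=2^{-jQ}\zeta(\delta_{2^{-j}}(x^{-1}z))$ and $\tilde w(z)=w_j(x^{-1}z)$. Then $\langle\zeta,h\rangle_j(x)=\int\tilde\zeta h$ for bounded $h$. Also $|\tilde\zeta|\le\tilde w$, and

$$|\tilde\zeta(z)-\tilde\zeta(z')|\le C\min(1,2^{-j}|z^{-1}z'|)\,(\tilde w(z)+\tilde w(z')).\tag{5.9}$$

We test each term of (5.8) against $\tilde\zeta$. By symmetry of $A_{i+1}$,

$$\int\tilde\zeta\,(I-A_{i+1})F_i=\frac12\iint(\tilde\zeta(z)-\tilde\zeta(z'))(F_i(z)-F_i(z'))\,w_{i+1}(z^{-1}z')\,dz\,dz'.$$

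By (5.9), its absolute value is at most

$$C2^{-j}\iint\tilde w(z)\,|z^{-1}z'|\,w_i(z^{-1}z')\,|F_i(z)-F_i(z')|\,dz\,dz'.$$

Insert $F_{i+1}(z'')$ between $F_i(z)$ and $F_i(z')$, and average over $|z^{-1}z''|\le2^i$. Replacing $z$ by $z''$ changes $\tilde w(z)$ and $(2^i+|z^{-1}z'|)\,w_i(z^{-1}z')$ by bounded factors. So (5.7), applied at $z''$ to each of the two differences, gives

$$\Big|\int\tilde\zeta\,(I-A_{i+1})F_i\Big|\le C2^{i-j}A_j\sqrt{\Delta_i}(x)\le C2^{i-j}\sqrt{A_j\Delta_i(x)}.$$

Next, (5.9) implies $|(A_l-I)\tilde\zeta|\le C2^{l-j}\tilde w$ for $l\le j$. Indeed, for $|y|\le2^j$ we have $\tilde w(zy)\le C\tilde w(z)$. For $|y|>2^j$ we use $w_l(y)\le C2^{4(l-j)}w_j(y)$ and $w_j*w_j\le Cw_j$. So the remaining terms of index $i$ in (5.8) contribute at most $C(j-i)2^{i-j}A_j\Delta_i(x)$. Since $\Delta_i\le C$, we conclude by Cauchy–Schwarz that

$$|\langle\zeta,H_j-F_j\rangle_j|\le C\sum_{i<j}(j-i)2^{i-j}\sqrt{A_j\Delta_i}\le C\sqrt{g_j}\le C.\tag{5.10}$$

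Suppose that $\int\zeta=0$. Choose $x'$ with $|x^{-1}x'|\le2^j$ and $\Delta_j(x')\le CA_j\Delta_j(x)$. Subtract the constant $F_{j+1}(x')$ from $F_j$ and use (5.7) at $x'$. This gives $|\langle\zeta,F_j\rangle_j(x)|\le C\sqrt{g_j(x)}$, and (5.5) follows from (5.10).

Finally, $F_j\le u_j-1\le C2^{-jQ}\|f-1\|_1$. Together with (5.10), this gives (5.6). □

5.3. *The occupation estimate.* For $E\subset\mathbb G$, let $E^+$ be its $1$-neighborhood and $|E^+|$ the Haar measure of that neighborhood.

LEMMA 3. *Let $(Y_n)$ be an elliptic walk. For integers $J\ge0$ and $T\ge4^J$, Borel sets $E_n$, and $\lambda\ge1$,*

$$\log\lambda\sum_{n=4^J}^T\mathbf P[Y_n\in E_n]\le CT+C\lambda2^{-JQ}\sum_{n=4^J}^T|E_n^+|.\tag{5.11}$$

PROOF. We may assume that the right side is finite. For $m<0$, let $a_m$ be a fixed element of $\mathcal A$.

Fix $n\in[4^J,T]$ and apply Lemma 2 to $f=1+\lambda1_{E_n^+}$. For $0\le j\le J$, let $b_j\in\mathcal A$ be the average of $a_m$ over $n-2\cdot4^j\le m<n-4^j$. It is $\mathcal F_{n-4^j}$-measurable. Put

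$$U_j=\mathbf E\big[(P^{b_j}_{4^j}H_j)(Y_{n-4^j})\big].$$

The function $H_0$ is nonnegative, is at least $\log\lambda-C$ on $E_n$, and satisfies $|H_0(xy)-H_0(x)|\le C\log(1+|y|)$. With (H) and (5.6), this gives

$$U_0\ge\mathbf P[Y_n\in E_n]\log\lambda-C,\qquad U_J\le C+C\lambda2^{-JQ}|E_n^+|.\tag{5.12}$$

*Step 1: comparison of consecutive scales.* Fix $j<J$, and put $\ell=4^j$, $m_0=n-4\ell$, $m_1=n-\ell$ and $b=b_{j+1}$. For $m_0\le m\le m_1$ define

$$W(x,m)=P^b_{n-m}H_j(x),\qquad\Sigma_m=\sum_{m_0\le i<m}(a_i-b).$$

Put also $\Theta=\mathbf Eg_j(Y_{m_0})$ and

$$\epsilon_j(n)^2=\frac1\ell+\mathbf E|b_j-b_{j+1}|^2+\mathbf E\Big|\frac{\Sigma_{m_1}}\ell\Big|^2+\frac1\ell\sum_{m_0<m\le m_1}\mathbf E\Big|\frac{\Sigma_m}\ell\Big|^2.$$

We claim that

$$U_j\le U_{j+1}+C\epsilon_j(n)^2.\tag{5.13}$$

Since $g_j$ is slow, (H) gives $P^b_{4\ell}g_j\ge cg_j$, and (5.2) gives $\mathbf Eg_j(Y_m)\le C\Theta$ for $m_0\le m\le m_1$. The first of these bounds and $H_{j+1}=H_j+g_j$ yield

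$$U_{j+1}\ge\mathbf EW(Y_{m_0},m_0)+c\Theta.\tag{5.14}$$

The kernel $q^{b_j}-q^b$ has integral zero. So (H) and (5.5) give $|P_\ell^{b_j}H_j-P_\ell^bH_j|\le C|b_j-b|\sqrt{g_j}$, and therefore

$$U_j\le\mathbf EW(Y_{m_1},m_1)+C\epsilon_j(n)\sqrt\Theta.\tag{5.15}$$

Treat $m$ as a real variable in $W$, so that $\partial_mW+L_bW=0$. Derivatives of $W$ in $x$ act on the heat kernel as right invariant derivatives, and thus produce Schwartz kernels of integral zero. Hence (5.5) gives

$$|X^I\partial_m^pW(x,m)|\le C_{I,p}\,\ell^{-|I|/2-p}\sqrt{g_j(x)},\qquad|I|+p\ge1.$$

Let $D_m$ be the matrix $(X_iX_{i'}W)(Y_m,m)$. Recall that $b$ is $\mathcal F_{m_0}$-measurable and that $\bar\xi_{m+1}$ has conditional mean zero. Then (5.1) gives

$$\mathbf E[W(Y_{m+1},m+1)-W(Y_m,m)\mid\mathcal F_m]=(a_m-b)\cdot D_m+O\big(\ell^{-3/2}\sqrt{g_j(Y_m)}\big),$$

$$|D_m|\le C\ell^{-1}\sqrt{g_j(Y_m)},\qquad\big|\mathbf E[D_{m+1}-D_m\mid\mathcal F_m]\big|\le C\ell^{-2}\sqrt{g_j(Y_m)}.$$

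Summation by parts gives

$$\sum_{m_0\le m<m_1}(a_m-b)\cdot D_m=\Sigma_{m_1}\cdot D_{m_1}-\sum_{m_0\le m<m_1}\Sigma_{m+1}\cdot(D_{m+1}-D_m).$$

Here $\Sigma_{m+1}$ is $\mathcal F_m$-measurable. Taking expectations and using Cauchy–Schwarz, we find

$$\mathbf EW(Y_{m_1},m_1)\le\mathbf EW(Y_{m_0},m_0)+C\epsilon_j(n)\sqrt\Theta.$$

With (5.14) and (5.15), this gives $U_j\le U_{j+1}-c\Theta+C\epsilon_j(n)\sqrt\Theta$. Maximizing over $\Theta$ proves (5.13).

*Step 2: summation over the terminal time.* Regard $b_j-b_{j+1}$ and $\Sigma_{n-p}/\ell$, for $\ell\le p<4\ell$, as functions of $n$. Each has the form $\sum_i\kappa(i)a_{n-i}$, where $\kappa$ is a deterministic sequence supported in $[1,8\ell]$, with sum zero and total variation at most $C/\ell$. Its Fourier transform satisfies

$$|\hat\kappa(\theta)|\le C\min\big(4^j|\theta|,(4^j|\theta|)^{-1}\big),\qquad|\theta|\le\pi.$$

The squares of these bounds have a bounded sum over $j$. Only the matrices $a_m$ with $|m|\le T$ occur. Apply Plancherel's theorem to this bounded finite sequence, separately on each trajectory. We obtain

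$$\sum_{n=4^J}^T\sum_{j<J}\epsilon_j(n)^2\le CT.$$

Summing (5.13) over $j$ and $n$ and using (5.12) proves (5.11). □

5.4. *Proof of Proposition 1.* We use standard facts on nilpotent groups [23]. Choose $h_1,\dots,h_k\in N$ projecting to a basis of the abelianization modulo torsion. They generate a subgroup of finite index, and we replace $N$ by it. We may assume that $\phi(h_i)$ is the $i$th coordinate vector. Let $\sigma$ be the step of $N$.

The elements $\exp X_i$ generate a cocompact lattice $\Lambda\subset\mathbb G$, which is the free nilpotent group of rank $k$ and step $\sigma$. Its word norm is comparable to $|\cdot|$. Let $\rho:\Lambda\to N$ be the homomorphism sending $\exp X_i$ to $h_i$. Then

$$\phi(\rho z)=\bar z,\qquad d(\rho z,\rho z')\le C|z^{-1}z'|.\tag{5.16}$$

The elements $\nu(x)^{-1}\nu(xs)$, with $x\in G$ and $s\in\Gamma$, form a finite set. Choose a preimage in $\Lambda$ for each of them. Every path in $G$ then lifts to a path in $\Lambda$ with bounded steps. In particular we obtain $\tilde S_n\in\Lambda$ with $\rho\tilde S_n=\nu(S_n)$. Put

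$$Y_n=\tilde S_n\exp\chi(S_n).$$

This process has bounded increments, and $\bar Y_n=\Phi(S_n)$ is a martingale.

For $x=\nu(x)t$, the point $x'=\nu(x)h_i^pt$ is within distance $Cp$ of $x$. Moreover $\Phi(x')-\Phi(x)$ differs from $p\,\phi(h_i)$ by at most $2\sup|\chi|$. Fix $p$ large, and then an integer $n_0\ge Cp$. The walk goes from $x$ to each such $x'$ in exactly $n_0$ steps with probability at least $\alpha^{n_0}$. So the $n_0$-step covariance of $\Phi(S_n)$ is uniformly elliptic. Thus $(Y_{i+jn_0})_{j\ge0}$ is an elliptic walk for each $0\le i<n_0$.

Now (2.1) follows from (5.2) and (5.16). For (2.2), lift a geodesic from $x$ to $y$. Its endpoint $\tilde y$ satisfies $\rho\tilde y=\nu(y)$ and $|\tilde S_0^{-1}\tilde y|\le Cd(x,y)$. For large $n$, apply (5.3), with a smaller $\eta$, in the residue class of $n$, and use (5.16). For bounded $n$, use $p_n(x,y)\ge\alpha^n$.

For (2.3), we may assume that $\varepsilon<1$ and that $r$ is large, since otherwise $E$ is empty for small $\delta$. By (5.2), choose $K=K(\varepsilon)$ so that, with probability at least $1-\varepsilon/3$, the lift stays in

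$$\mathcal B=\{z\in\Lambda:|\tilde S_0^{-1}z|\le Kr\}$$

up to time $r^2$.

Each fiber of $\rho$ meets $\mathcal B$ in at most $C_Kr^Q/|B_r|$ points. Indeed, lifting geodesics gives a set $\mathcal T\subset\Lambda$ of at least $c|B_r|$ elements, of norm at most $Cr$, on which $\rho$ is injective. If $\mathcal Z$ is the part of a fiber in $\mathcal B$, multiplication maps $\mathcal Z\times\mathcal T$ injectively into a ball of $\Lambda$ of radius $(K+C)r$. That ball has at most $C_Kr^Q$ points.

Let $E_n$ be the $\sup|\chi|$-neighborhood in $\mathbb G$ of the set of $z\in\mathcal B$ such that $\rho z=\nu(y)$ for some $(y,n)\in E$. The fiber bound gives

$$\sum_n|E_n^+|\le C_K\,\delta\,r^{Q+2}.$$

If $(S_n,n)\in E$ and $\tilde S_n\in\mathcal B$, then $Y_n\in E_n$. Choose $J$ maximal with $n_0(4^J+1)\le\varepsilon r^2/3$. The times before $n_0(4^J+1)$ contribute at most $\varepsilon r^2/3$ to (2.3), and so does the event that the lift leaves $\mathcal B$. Apply Lemma 3 in each residue class, with $T=r^2$ and $\lambda=1/\delta$. It bounds the rest by $C_\varepsilon r^2/\log(1/\delta)$. This is at most $\varepsilon r^2/3$ for small $\delta$. □

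5.5. *Growth lemmas.* From here on we follow the scheme of Krylov and Safonov [18], with stacked cubes as in [16]. For an integer $r\ge1$, put $Z_r(x,n)=B_r(x)\times(n-r^2,n]$.

LEMMA 4. (i) *For each $\eta\in(0,1)$ there are $c,K>0$ with the following property. Suppose that $d(x,y)\le\min(n,\sqrt n/\eta)$, that $u\ge0$ is caloric in $B_{K\sqrt n}(x)\times[m,m+n]$, and that $u(\cdot,m)\ge1$ on $B_{\eta\sqrt n}(y)$. Then $u(x,m+n)\ge c$.*

(ii) *There is $\delta_0>0$ with the following property. Suppose that $u\ge0$ is caloric in $B_r(x)\times[n-r^2,n]$, and that $u<1$ on at most a fraction $\delta_0$ of $Z_r(x,n)$. Then $u(x,n)\ge\frac12$.*

PROOF. For (i), optional stopping, (2.1) and (2.2) give $u(x,m+n)\ge c_\eta-Ce^{-cK^2}$. Take $K$ large.

For (ii), use (2.1) to choose $\varepsilon<1$ so that the walk stays in $B_r(x)$ up to time $\varepsilon r^2$ with probability at least $\frac34$. Suppose that it does so, and that $(S_j,n-j)$ does not meet $\{u\ge1\}$ during this time. Then it makes at least $\varepsilon r^2$ visits to $\{u<1\}\cap Z_r(x,n)$. By (2.3) and Markov's inequality, this has probability at most $\frac14$ if $\delta_0$ is small. Optional stopping concludes the proof. □

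LEMMA 5. *There are $c,K_0>0$ with the following property. Suppose that $u\ge0$ is caloric in $B_{K_0r}(x)\times[n-4r^2,n]$, and that $u\ge1$ on at least half of $Z_r(x,n-2r^2)$. Then $u(\cdot,n)\ge c$ on $B_r(x)$.*

PROOF. For bounded $r$ this is ellipticity, so let $r$ be large.

Since $G$ is doubling, it has dyadic cubes [15]. That is, there are an integer $b\ge2$, constants $c_0\le1\le C_0$, and nested partitions $\mathcal D_l$, $l\ge0$, where $\mathcal D_0$ consists of single points. Each member of $\mathcal D_l$ contains a ball $B_{c_0b^l}(z)$ and has diameter at most $C_0b^l$. A *box of size* $\ell=b^l$ is a set $D\times(m-\ell^2,m]$, with $D\in\mathcal D_l$ and $m\in\ell^2\mathbf Z$.

Let $E$ be a finite set on which $u\ge\lambda$. Call a box *full* if $E$ occupies at least a fraction $1-\delta_1$ of it. If $\delta_1$ is small, then every full box satisfies

$$u(\cdot,m)\ge\lambda/2\quad\text{on }B_{c_0\ell/2}(z).\tag{5.17}$$

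When $c_0\ell\ge2$, this follows from Lemma 4(ii) with radius $\lfloor c_0\ell/2\rfloor$. Smaller boxes have bounded cardinality, so when full they are contained in $E$.

Choose integers $\kappa_1>\kappa_0\ge C_0$ such that

$$\vartheta=\frac{\kappa_1-\kappa_0}{(\kappa_1+1)(1-\delta_1)}>1.$$

The *stack* of a box $D\times(m-\ell^2,m]$ is $D\times(m+\kappa_0\ell^2,m+\kappa_1\ell^2]$. By (5.17) and Lemma 4(i), there is $c_1\in(0,1)$ such that $u\ge c_1\lambda$ on the stack of the parent of any full box.

Let $\ell_*$ be a power of $b$, and suppose that no box of size $\ell_*$ is full. For each point of $E$, take the largest full box of size less than $\ell_*$ containing it. Let $U$ be the union of the parents of these boxes. None of the parents is full, and the maximal ones are disjoint. So $|E|\le(1-\delta_1)|U|$.

Let $E'$ be the union of the stacks of these parents. Then $u\ge c_1\lambda$ on $E'$, and

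$$|E'|\ge\frac{\kappa_1-\kappa_0}{\kappa_1+1}\,|U|\ge\vartheta|E|.$$

To check the first inequality, work on the time line over each point of $G$. Extend each component of $E'$ backwards by $(\kappa_0+1)/(\kappa_1-\kappa_0)$ times its length. The extended components cover $U$.

Start with $E=\{u\ge1\}\cap Z_r(x,n-2r^2)$, and repeat the operation $E\mapsto E'$ as long as no box of size $\ell_*$ is full. Choose $p$, independent of $r$, with $\vartheta^p|Z_r|/2>2r^2|B_{2r}|$. Each operation moves points by at most $C_0\ell_*$ in space, and forward by at most $(\kappa_1+1)\ell_*^2$ in time. We may therefore choose $\ell_*\ge cr$ so small that $p$ operations remain within

$$B_{2r}(x)\times(n-3r^2,\,n-\tfrac32r^2].$$

For $K_0$ large, all the applications of Lemma 4 above then take place where $u$ is caloric.

By the choice of $p$, the operation cannot be performed $p$ times. So some box of size $\ell_*$ meeting this cylinder is full, with $\lambda\ge c_1^p$. Now (5.17) and Lemma 4(i) give the conclusion. □

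5.6. *Proof of Theorem 3.* We first prove that there is an integer $K\ge4$ with the following property. Let $R\ge1$ be an integer, $d(x_0,y_0)\le R$ and $R^2\le n_1-n_0\le4R^2$. If $u\ge0$ is caloric in $B_{KR}(x_0)\times[n_0-R^2,n_1]$, then

$$u(x_0,n_0)\le Cu(y_0,n_1).\tag{5.18}$$

By ellipticity we may assume $R\ge8$. We may also assume $u(x_0,n_0)>0$.

Let $x\in B_R(x_0)$, $n_0-R^2\le n\le n_0+1$ and $1\le r\le R$. There is a constant $\gamma>0$ such that

$$u(\cdot,n)\ge\lambda\ \text{ on }B_r(x)\quad\Longrightarrow\quad u(y_0,n_1)\ge c(r/R)^\gamma\lambda.\tag{5.19}$$

Indeed, Lemma 4(i) carries a lower bound on $B_r(x)$ to one on $B_{2r}(x)$ in time $2r^2$, losing a constant factor. Repeat this while the radius is less than $R/8$, which takes time at most $R^2/24$. One further application reaches $(y_0,n_1)$.

On $B_R(x_0)\times[n_0-R^2,n_0]$ consider the weight

$$\omega(x,n)=R-\max\big(d(x,x_0),\sqrt{n_0-n}\big).$$

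Let $(x,n)$ maximize $\omega^\gamma u$, and write $\omega_*=\omega(x,n)$ and $u_*=u(x,n)$. Then $u(x_0,n_0)\le(\omega_*/R)^\gamma u_*$. It therefore suffices to prove

$$u(y_0,n_1)\ge c(\omega_*/R)^\gamma u_*.\tag{5.20}$$

Put $r=\lfloor\varepsilon\omega_*\rfloor$, where $\varepsilon$ is a small constant chosen below. If $r=0$, use (5.19) together with $u(\cdot,n+1)\ge\alpha u_*$ on $B_1(x)$.

Let $r\ge1$. On $B_{K_0r+1}(x)\times[n-4r^2,n]$ the weight is at least $(1-(K_0+2)\varepsilon)\omega_*$. So $u\le(1+\theta)u_*$ there, where $\theta\to0$ as $\varepsilon\to0$. Suppose that $u\le u_*/2$ on half of $Z_r(x,n-2r^2)$. Lemma 5, applied to $(1+\theta)u_*-u$, then gives $\theta u_*\ge cu_*/2$. We fix $\varepsilon$ so small that this is impossible.

Hence $u\ge u_*/2$ on half of that cylinder. Lemma 5 now gives $u(\cdot,n)\ge cu_*$ on $B_r(x)$, and (5.19) gives (5.20). This proves (5.18).

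Finally, let $(y,n)$ and $(y',n')$ lie in the earlier and the later cylinder of (2.4), respectively. Join $y$ to $y'$ by a path of length at most $2r$ inside $B_r(x)$. If $r<K$, ellipticity applies, because $2r\le r^2\le n'-n$.

Otherwise put $R=\lfloor r/K\rfloor$ and $p=\lfloor(n'-n)/R^2\rfloor$, so that $K^2\le p\le12K^2$. Divide $[n,n']$ into $p$ intervals with lengths in $[R^2,2R^2]$, and divide the path into $p$ pieces of length at most $R$. Applying (5.18) to each piece gives $u(y,n)\le C^pu(y',n')$. This proves Theorem 3. □
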